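\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\BA}{\mathbb A}\newcommand{\BC}{\mathbb C}\newcommand{\BZ}{\mathbb Z}
\newcommand{\cD}{\mathcal D}\newcommand{\cH}{\mathcal H}\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}\newcommand{\cO}{\mathcal O}
\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}\newcommand{\fn}{\mathfrak n}
\newcommand{\sK}{\mathsf K}\newcommand{\sN}{\mathsf N}
\newcommand{\half}{\tfrac12}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Jor}{Jor}\DeclareMathOperator{\MC}{MC}

\title[Kazhdan--Lusztig algorithm for holonomic modules]{A Kazhdan--Lusztig Algorithm for Holonomic Modules with Arbitrary Infinitesimal Characters}
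\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{17B10, 32C38}

\begin{document}

\begin{abstract}
We extend the Kazhdan--Lusztig algorithm and the character formula for Whittaker modules to all irreducible holonomic modules over a complex semisimple Lie algebra. The infinitesimal character is arbitrary, and no subalgebra is assumed to act locally finitely. The input of the algorithm consists of middle convolutions and nearby cycles along affine lines. For the irreducible modules on which a codimension one subalgebra of $\fn$ acts locally nilpotently, we solve the recursion and obtain a closed formula in Kazhdan--Lusztig polynomials and sizes of Jordan blocks. Zhao's formula for Whittaker modules is the case with no Jordan blocks.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\fg$ be a complex semisimple Lie algebra with a Borel subalgebra $\fh+\fn$. A finitely generated $\fg$-module is a \emph{Whittaker module} if $\fn$ and the center of the enveloping algebra act on it locally finitely. Kostant \cite{Kos} described these modules for non-degenerate characters of $\fn$, and McDowell \cite{McD} constructed standard modules in general. Their composition multiplicities were determined by Mili\v ci\'c--Soergel \cite{MS} for regular integral infinitesimal characters and by Backelin \cite{Bac} for all of them. Romanov \cite{Rom} found a geometric algorithm in the integral case. Zhao \cite{Zha} extended it to arbitrary infinitesimal characters and expressed the irreducible characters through parabolic Kazhdan--Lusztig polynomials of the integral Weyl group.

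These algorithms, like those for highest weight modules \cite{KL} and Harish-Chandra modules \cite{LV}, rely on a group with finitely many orbits on the flag variety. Much less is known without one. Block \cite{Blo} classified the irreducible $\mathfrak{sl}_2$-modules. Mazorchuk--Stroppel \cite{MaS} found the rough structure of generalized Verma modules in type $A$. Losev \cite{Los} computed characters for finite $W$-algebras at integral central character, and Mackaay--Mazorchuk--Miemietz \cite{MMM} studied projective functors on irreducible holonomic modules. We know of no Kazhdan--Lusztig algorithm that assumes no equivariance. This paper gives one, by removing the hypothesis on $\fn$ from Zhao's theorem and keeping only holonomicity.

\subsection{The character formula}\label{sec:formula}

Let $G\supset B=HN$ be the simply connected group and its Borel subgroup. Write $\Sigma\supset\Sigma^+\supset\Pi$ for the roots, the roots in $\fn$ and the simple roots, and $W$ for the Weyl group, with longest element $w_0$. For $\lambda\in\fh^*$ let $\Sigma_\lambda^+$ be the set of positive roots with $\alpha^\vee(\lambda)\in\BZ$, and let $W_\lambda$ be the integral Weyl group. Call $\lambda$ \emph{antidominant} if no $\alpha^\vee(\lambda)$ with $\alpha\in\Sigma^+$ is a positive integer. Let $\cD_\lambda$ be the twisted differential operators on $X=G/B$, normalized by $\cD_{-\rho}=\cD_X$. An irreducible $\fg$-module is \emph{holonomic} if it is the space of sections of an irreducible holonomic $\cD_\lambda$-module with $\lambda$ antidominant.

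The twist is $N$-equivariantly trivial on each Schubert cell $i_w\colon X_w\to X$. A \emph{parameter} is a pair $(w,F)$, where $F$ is any irreducible holonomic $\cD$-module on the affine space $X_w$. Set
\[
\cM_\lambda(w,F)=i_{w!}F,\qquad \cL_\lambda(w,F)=i_{w!*}F,
\]
and denote their global sections by $M(w,F)$ and $L(w,F)$. For $F=\cO$ and antidominant regular $\lambda$, these are the Verma module $M(w\lambda)$ and its irreducible quotient $L(w\lambda)$. Exponential modules $F$ give Whittaker modules. As in \cite{Zha}, a character formula is an identity in the Grothendieck group.

\begin{theorem}[Character formula]\label{thm:char}
Let $\lambda$ be antidominant regular. Every irreducible holonomic $\fg$-module with the infinitesimal character of $\lambda$ is $L(w,F)$ for exactly one parameter, and
\[
[L(w,F)]=[M(w,F)]+\sum_{y<w}\sum_{F'}P^\lambda_{w,F;\,y,F'}(-1)\,[M(y,F')].
\]
The sum is finite, and the polynomials are computed by Theorem \ref{thm:alg}.
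\end{theorem}

The singular case is Corollary \ref{cor:sing}. For the class of modules nearest to Whittaker modules we can solve the recursion. To state the answer we need some notation.

Let $E$ be a holonomic module on $Z\times\BC^*$, with coordinate $\tau$ on $\BC^*$, and let $a\in\BC/\BZ$. The unipotent nearby cycles of $E\otimes\tau^{-a}$ at $\tau=0$ carry a nilpotent endomorphism $\sN$. Put
\[
\Jor^a_k(E)=(\ker\sN\cap\im\sN^{k-1})/(\ker\sN\cap\im\sN^{k}),\qquad k\ge1 .
\]
This is a holonomic module on $Z$. If $Z$ is a point, its dimension $n^a_k$ is the number of Jordan blocks of size $k$ and exponent $a$ in the regular part of $E$ at $0$. We then put $n^a=\sum_kn^a_k$.

Now let $\eta\ne0$ be a character of $\fn$, and let $\Theta\subseteq\Pi$ be the set of simple roots on whose root spaces it is nonzero. Let $w^C$ be the longest element of $C\in W_\Theta\backslash W$. Then $\eta$ integrates to a map $X_{w^C}\to\BA^1$. For $x\in W$ put
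\[
a(x)=\sum_{\gamma\in\Theta}\langle x\lambda,\varpi_\gamma^\vee\rangle\in\BC/\BZ,\qquad
e_\lambda(x)=\#\{\gamma\in\Sigma_\Theta^+\mid x^{-1}\gamma\in\Sigma_\lambda^+\},
\]
where the $\varpi^\vee_\gamma$ are the fundamental coweights. For an irreducible $\cD$-module $E$ on $\BC^*$, take the irreducible module on $\BA^1$ whose Fourier transform restricts to $E\otimes\tau^{-a(w^C)}$. Let $F_C$ be its pullback to $X_{w^C}$.

Let $P^\lambda_{CD}$ be the Whittaker Kazhdan--Lusztig polynomials of \cite{Zha}, with $P^\lambda_{CC}=1$ and extended by zero. Let $(Q^\lambda_{xz})$ be the inverse of the corresponding matrix for $\Theta=\varnothing$. Define integers $\mu^i_{Cz}$ by
\begin{equation}\label{eq:m}
m_{Cz}:=\sum_{D\in W_\Theta\backslash W}\ \sum_{x\in D}P^\lambda_{CD}\,(-q)^{-e_\lambda(x)}\,Q^\lambda_{xz}=\sum_i\mu^i_{Cz}(-q)^i .
\end{equation}

\begin{theorem}[Closed formula]\label{thm:line}
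Let $\lambda$ be antidominant regular. The irreducible $\fg$-modules with the infinitesimal character of $\lambda$ on which $\ker\eta$ acts locally nilpotently are the $L(z\lambda)$, $z\in W$, and the $L(w^C,F_C)$, for all $C$ and $E$. Moreover,
\begin{multline*}
[L(w^C,F_C)]=\sum_DP^\lambda_{CD}(-1)\Big([M(w^D,F_D)]+n^{a(w^D)}[M(w^D\lambda)]\Big)\\
-\sum_{z\in W}\sum_{k\ge1}n_k^{a(z)}\Big(\sum_{-k<i\le k}\mu^i_{Cz}\Big)[L(z\lambda)] .
\end{multline*}
\end{theorem}

Every subalgebra of codimension one in $\fn$ has the form $\ker\eta$, and holonomicity is not assumed here. If $E$ is supported at a point, all $n^a_k$ vanish and we recover the formula of \cite[\S1.1]{Zha}. For $\mathfrak{sl}_2$ the theorem covers every irreducible module with regular infinitesimal character.

\subsection{The algorithm and an outline of proof}\label{sec:introalg}

For a smooth variety $Z$, let $\sK(Z)$ be the free $\BZ[q^{\pm1}]$-module on the irreducible holonomic $\cD_Z$-modules. A bar denotes the substitution $q\mapsto q^{-1}$ in the coefficients. Put
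\[
\cH=\bigoplus_{w\in W}\sK(X_w).
\]
We write $f(w)$ for the components of $f\in\cH$, and $\delta_{w,A}$ for the element whose only component is $A\in\sK(X_w)$.

Let $s$ be the reflection in $\alpha\in\Pi$, let $c=\alpha^\vee(\lambda)$, and suppose $ws>w$. The map $p\colon X_{ws}\to X_w$, $nwsB\mapsto nwB$, is a principal $\mathbb G_a$-bundle. Trivialize it, and let $\widehat F$ be the Fourier transform along the fibers, a module on $X_w\times\BA^1_\tau$. Let $p^\dagger$ be the exact pullback.

Suppose an irreducible $F$ on $X_{ws}$ is not a pullback. Then $E=\widehat F|_{\tau\ne0}$ is irreducible. Katz's \emph{middle convolution} $\MC_cF$ \cite{Kat} is the irreducible module whose Fourier transform restricts to $E\otimes\tau^{-c}$. Set
\[
J_aF=\sum_{k\ge1}(-q)^k[\Jor^a_k(E)]\in\sK(X_w).
\]
For such $F$, and for irreducible $F'$ on $X_w$, define linear maps $\pi=\pi_{w,s}$ and $\kappa$ by
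\begin{equation}\label{eq:pikappa}
\begin{aligned}
&\pi(p^\dagger F')=F',&&\pi F=-J_0F,\\
&\kappa(p^\dagger F')=0,&&\kappa F=\MC_cF+p^\dagger J_cF&&\text{if }c\notin\BZ,\\
&\kappa=q^{-1}p^\dagger\pi-q&&&&\text{if }c\in\BZ.
\end{aligned}
\end{equation}
Define $I_s^\lambda\colon\cH\to\cH$ by imposing, for all $w$ with $ws>w$,
\begin{equation}\label{eq:I}
(I_s^\lambda f)(w)=\pi f(ws),\qquad (I_s^\lambda f)(ws)=p^\dagger f(w)+\kappa f(ws).
\end{equation}
In such combinatorial statements $\lambda$ is taken modulo the root lattice. Thus $s\lambda=\lambda$ when $c\in\BZ$.

\begin{theorem}[Kazhdan--Lusztig algorithm]\label{thm:alg}
There is a unique family of elements $\varphi_\lambda(w,F)\in\cH$, indexed by all $\lambda$ and all parameters, with the following properties.
\begin{enumerate}
\item $\varphi_\lambda(w,F)=\delta_{w,F}+\sum_{y<w}\sum_{F'}P^\lambda_{w,F;\,y,F'}\,\delta_{y,F'}$, with coefficients in $q\BZ[q]$.
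\item If $\alpha\in\Pi$ is integral for $\lambda$, then $(I^\lambda_s+q)\varphi_\lambda(w,F)$ is a combination of elements $\varphi_\lambda(y,F')$ with bar-invariant coefficients.
\item If $\alpha\in\Pi$ is not integral for $\lambda$, then $I^\lambda_s\varphi_\lambda(w,F)$ is one of the $\varphi_{s\lambda}(y,F')$.
\end{enumerate}
The semilinear involutions $\beta_\lambda$ of $\cH$ that fix these elements are given by the recursion
\begin{equation}\label{eq:bar}
(\beta_\lambda f)(w_0)=\overline{f(w_0)},\qquad
(\beta_\lambda f)(w)=\pi_{w,s}\big((\beta_{s\lambda}I^\lambda_sf)(ws)\big)\quad(ws>w).
\end{equation}
Finally, $\cM_\lambda(w,F)$ has a filtration with semisimple layers for which the following holds. The multiplicity of $\cL_\lambda(y,F')$ in the $k$-th layer is the coefficient of $(-q)^k\varphi_\lambda(y,F')$ in $\delta_{w,F}$.
\end{theorem}

The polynomials are obtained from $\beta_\lambda$ in finitely many steps (\S\ref{sec:unique}). So the behavior of $F$ along the whole, usually singular, boundary of a Schubert variety is determined by operations along affine lines.

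The proof follows the pattern of \cite{KL,LV,Zha}: weights give (1), the decomposition theorem gives (2), and non-integral intertwining functors give (3). Two things change. First, there is no parity vanishing in this generality, so we record weights instead of cohomological degrees. We use Mochizuki's twistor modules, in the role that Hodge modules play in \cite{DV}. Second, the usual induction upward from the smallest cell cannot reach all parameters. We determine $\beta_\lambda$ downward from the open cell instead.

The input of the general algorithm is not combinatorial, and \S\ref{sec:example} shows that the answer does depend on the Jordan blocks. We compute composition multiplicities, not the individual local cohomology modules. We do not treat non-holonomic modules, for which even the tensor product of an irreducible module with a finite dimensional one can have infinite length \cite{Sta}.

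\subsection{Outline of the paper}

In \S\ref{sec:prelim} we collect the facts about weights. In \S\ref{sec:int} we identify \eqref{eq:I} with the intertwining functor. The algorithm is proved in \S\ref{sec:alg} and the character formula in \S\ref{sec:char}. In \S\ref{sec:fam} we find $\beta_\lambda$ explicitly for modules on which $[\fn,\fn]$ acts locally nilpotently, and deduce Theorem \ref{thm:line}. An example is worked out in \S\ref{sec:example}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Weights}

We use algebraic mixed twistor $\cD$-modules \cite{Mo15}, and only those whose weight-graded pieces are purely imaginary in the sense of \cite{Mo11}. We call them \emph{mixed modules}. The following facts are due to Mochizuki; see \cite[Chapters 18 and 19]{Mo11} and \cite[Chapters 7, 11 and 14]{Mo15}.
\begin{enumerate}
\item[(T1)] Mixed modules form an abelian category with an exact faithful functor to holonomic modules. They have finite weight filtrations, and morphisms are strict. Direct images, inverse images and external products lift to the bounded derived categories, and satisfy base change and the projection formula. A twist $(\half)$ lowers weights by one and preserves the underlying module.
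\item[(T2)] Every irreducible holonomic module underlies a pure module of weight $0$, unique up to isomorphism. Every pure module is a direct sum of twists of these.
\item[(T3)] If $f$ is projective and $A$ is pure of weight $0$, then $H^if_*A$ is pure of weight $i$, and $H^{-i}f_*A\cong H^if_*A(i)$. If $f$ is smooth of relative dimension $d$, then $f^\dagger=f^*[d](d/2)$ is exact and preserves weights. So does tensoring with a rank one connection whose fibers have weight $0$.
\item[(T4)] Let $j$ be the inclusion of the complement of a Cartier divisor, and let $E$ be pure of weight $0$. Then $j_!E$ has weights $\le0$, $j_*E$ has weights $\ge0$, and $\gr_0j_!E=j_{!*}E$. For the divisor $i\colon\{\tau=0\}\to Z\times\BA^1$ and $k\ge1$, the module underlying $\gr_{-k}j_!E$ is $i_*\Jor^0_k(E)$.
\end{enumerate}
The last assertion combines the exact sequence $0\to i_*\ker\sN\to j_!E\to j_{!*}E\to0$ with the fact that the weight filtration on nearby cycles is the monodromy filtration centered at $-1$. Every functor used below is built from those in (T3) and (T4), which preserve the purely imaginary class.

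Irreducible modules are always given weight $0$. For a complex $A$ of mixed modules on $Z$ put
\[
[A]=\sum_{i,k}(-1)^i(-q)^{-k}[\gr_kH^iA]\in\sK(Z),
\]
where the terms on the right are the underlying semisimple modules. By (T1) and (T2), this identifies $\sK(Z)$ with the Grothendieck group. The operation $[1](\half)$ acts as multiplication by $q$. Setting $q=-1$ forgets the weights.

The Fourier transform of a complex $A$ on $Z\times\BA^1_u$ is
\[
\widehat A=\mathrm{pr}_{\tau!}(\mathrm{pr}_u^\dagger A\otimes e^{u\tau}),
\]
where $\mathrm{pr}_u$ and $\mathrm{pr}_\tau$ are the projections from $Z\times\BA^1_u\times\BA^1_\tau$. The next lemma is the familiar purity of the Fourier transform; compare \cite{Vir} for Hodge modules.

\begin{lemma}\label{lem:FT}
The Fourier transform is exact and preserves irreducibility and weights.
\end{lemma}

\begin{proof}
On underlying modules it is the usual Fourier transform. This is an exact equivalence, and is unchanged if $\mathrm{pr}_{\tau!}$ is replaced by $\mathrm{pr}_{\tau*}$. By (T1), the two versions also agree on mixed modules. Compactify $\BA^1_u$ and apply (T3) and (T4) to a module of weight $0$. The first version has weights $\le0$ and the second has weights $\ge0$.
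\end{proof}

\subsection{Localization}\label{sec:loc}

Let $\cL$ be an irreducible $\cD_\lambda$-module. The generic point of its support lies in a unique cell $X_w$. This cell is closed in the open set $U=wN^-B/B$, whose complement is a divisor. By Kashiwara's equivalence, $\cL|_U$ is the direct image of an irreducible module $F$ on $X_w$. Since $\cL$ embeds in the direct image of $\cL|_U$, it is holonomic exactly when $F$ is, and then $\cL=\cL_\lambda(w,F)$. So parameters classify the irreducible holonomic $\cD_\lambda$-modules.

We regard $\cD_\lambda$-modules as monodromic modules on the $H$-torsor $Y=G/N\to X$; see \cite{BB93}. Choose representatives $\dot w$. The section $\sigma_w(nwB)=n\dot wN$ identifies the preimage of $X_w$ with $X_w\times H$. The irreducible $\lambda$-monodromic holonomic modules there are the $F\boxtimes h^{-\lambda}$. Translation by $H$ does not change their isomorphism classes, so the choice of $\dot w$ does not matter.

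Let $\mathfrak D_\lambda$ be the category of complexes of mixed modules on $Y$ whose composition factors are $\lambda$-monodromic. With $r=\dim H$, define
\[
A(w)=\sigma_w^*A[-r](-r/2),\qquad \nu(A)=\big([A(w)]\big)_{w\in W}\in\cH .
\]
The map $\nu$ is additive on distinguished triangles, and $\nu(\cM_\lambda(w,F))=\delta_{w,F}$. By (T4),
\begin{equation}\label{eq:layers}
\delta_{w,F}=\nu(\cL_\lambda(w,F))+\sum_{k\ge1}(-q)^k\,\nu\big((\gr_{-k}\cM_\lambda(w,F))(-k/2)\big).
\end{equation}
Each module in the sum is a finite direct sum of modules $\cL_\lambda(y,F')$ with $y<w$. Hence $\nu$ identifies the Grothendieck group of $\mathfrak D_\lambda$ with $\cH$.

\section{Intertwining functors}\label{sec:int}

\subsection{The action on cells}

Fix $\alpha\in\Pi$, its reflection $s$, and $c=\alpha^\vee(\lambda)$. Choose the root subgroup $x_\alpha$ and $\dot s$ to be the images of $\left(\begin{smallmatrix}1&u\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Let $p_1,p_2$ be the projections from
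\[
\{(gN,\;gx_\alpha(t)\dot sN)\mid g\in G,\ t\in\BC\}\subset Y\times Y.
\]
Both are $\BA^1$-bundles. Put
\[
\mathbb I_s=p_{1!}p_2^\dagger\colon\mathfrak D_\lambda\to\mathfrak D_{s\lambda}.
\]
Up to a twist by a line bundle, this is the conjugate by holonomic duality of the intertwining functor of \cite{BB83}.

Suppose $ws>w$. The $\mathbb G_a$-action on $X_{ws}$ is $u\cdot nwsB=n\dot wx_\alpha(u)\dot sB$. It is well defined because the stabilizer of $wsB$ in $N$ is normal in that of $wB$. Let $\mathrm{act}$ be the action map, and let $\cK_c$ be the $!$-extension to $\BA^1$ of the weight $0$ module $u^c$.

\begin{lemma}\label{lem:ops}
For a complex $A$ on $X_{ws}$ we have
\[
\pi[A]=[p_!A[1](\half)],\qquad \kappa[A]=[\mathrm{act}_!(\cK_c\boxtimes A)].
\]
If $i$ and $j$ are the inclusions of $\tau=0$ and $\tau\ne0$, then $\pi[A]=[i^*\widehat A]$. For $c\notin\BZ$, the Fourier transform of $\kappa[A]$ is $[j_!(j^*\widehat A\otimes\tau^{-c})]$.
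\end{lemma}

\begin{proof}
It is enough to consider irreducible $A$. By base change, $p_!A[1](\half)=i^*\widehat A$. If $A=p^\dagger F'$, then $\widehat A=i_*F'$, and we get $F'$. Otherwise $\widehat A=j_{!*}E$. Then (T4) and the triangle $j_!E\to\widehat A\to i_*i^*\widehat A$ give $[i^*\widehat A]=-J_0A$.

Suppose $c\in\BZ$. The module $\cK_c$ has the structure sheaf as a quotient of weight $0$, and the point module at $0$ as a submodule of weight $-1$. The convolution therefore has class
\[
p^\dagger[p_!A]-q[A]=q^{-1}p^\dagger\pi[A]-q[A].
\]

Suppose $c\notin\BZ$. Then $\cK_c$ is irreducible, and $\widehat\cK_c$ is the $!$-extension of $\tau^{-c}$, of weight $0$ by Lemma \ref{lem:FT}. By the projection formula, the Fourier transform of the convolution is $j_!(j^*\widehat A\otimes\tau^{-c})$. This vanishes if $A$ is a pullback. Otherwise its class is $\widehat{\MC_cA}+i_*J_cA$ by (T4). Lemma \ref{lem:FT} now gives the stated class of the convolution.
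\end{proof}

\begin{proposition}\label{prop:I}
For $A\in\mathfrak D_\lambda$ we have $\nu(\mathbb I_sA)=I_s^\lambda\nu(A)$.
\end{proposition}

\begin{proof}
Let $ws>w$. The fiber of $p_1$ over $n\dot wN$ is the curve $n\dot wx_\alpha(t)\dot sN$. This is the image under $\sigma_{ws}$ of a fiber of $p$. Base change gives $(\mathbb I_sA)(w)=p_!A(ws)[1](\half)$.

The fiber over $n\dot w\dot sN$ is the curve $n\dot w\dot sx_\alpha(t)\dot sN$. At $t=0$ this is $n\dot w\alpha^\vee(-1)N$, which contributes $p^\dagger[A(w)]$ to the class of $(\mathbb I_sA)(ws)$. For $t\ne0$, a calculation in $SL_2$ gives
\[
\dot sx_\alpha(t)\dot sN=x_\alpha(u)\dot s\,\alpha^\vee(u^{-1})N,\qquad u=-1/t.
\]
By additivity we may assume that $A$ is $F\boxtimes h^{-\lambda}$ over $X_{ws}$. Along this part of the curve it is then the pullback of $F$ by the action, tensored with $u^c$. The substitution $u\mapsto-u$ preserves $u^c$, so the contribution is $[\mathrm{act}_!(\cK_c\boxtimes F)]$. Lemma \ref{lem:ops} turns these expressions into \eqref{eq:I}.
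\end{proof}

\subsection{The quadratic relations}

\begin{lemma}\label{lem:quad}
If $c\in\BZ$, then $(I_s^\lambda+q)(I_s^\lambda-q^{-1})=0$. If $c\notin\BZ$, then $I_s^{s\lambda}I_s^\lambda=1$.
\end{lemma}

\begin{proof}
Let $c\in\BZ$ and $T=I^\lambda_s+q$. For $ws>w$,
\[
(Tf)(w)=qf(w)+\pi f(ws),\qquad (Tf)(ws)=q^{-1}p^\dagger\big((Tf)(w)\big).
\]
Since $\pi p^\dagger=1$, we get $T^2=(q+q^{-1})T$.

Let $c\notin\BZ$. The operator exchanges $\delta_{w,F'}$ and $\delta_{ws,p^\dagger F'}$. If $F$ is not a pullback, then
\begin{equation}\label{eq:nonint}
I^\lambda_s\delta_{ws,F}=\delta_{ws,\MC_cF}+\delta_{ws,p^\dagger J_cF}-\delta_{w,J_0F}.
\end{equation}
Apply $I_s^{s\lambda}$. The identities $\MC_{-c}\MC_cF=F$, $J_{-c}\MC_cF=J_0F$ and $J_0\MC_cF=J_cF$ show that the result is $\delta_{ws,F}$.
\end{proof}

\section{Main algorithm}\label{sec:alg}

We now prove Theorem \ref{thm:alg}.

\subsection{Existence}

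Set $\varphi_\lambda(w,F)=\nu(\cL_\lambda(w,F))$. Equation \eqref{eq:layers} gives the assertion about layers. Inverting it by induction on $w$ gives (1).

For (2), let $\alpha$ be integral, and let $P_\alpha$ be the corresponding minimal parabolic subgroup. The module $\cL=\cL_\lambda(w,F)$ has trivial monodromy along $\alpha^\vee(\BC^*)$. So it is the pullback of an irreducible module $\cL'$ on $Y'=Y/\alpha^\vee(\BC^*)$. By (T2), this also holds for the mixed modules.

The map $f\colon Y'\to G/[P_\alpha,P_\alpha]$ is a $\mathbb P^1$-bundle. The fiber of $p_1$ over a point $y$ maps isomorphically to the fiber of $f$ through the image of $y$, with that image removed. Hence, with the middle term pulled back to $Y$, there is a distinguished triangle
\[
\mathbb I_s\cL\longrightarrow f^\dagger f_*\cL'\longrightarrow\cL[1](\half).
\]
By Proposition \ref{prop:I}, the middle term has class $(I^\lambda_s+q)\varphi_\lambda(w,F)$. By (T3), it also has class
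\[
\sum_iq^{-i}\,\nu\big(f^\dagger H^if_*\cL'(i/2)\big).
\]
Here the modules are pure of weight $0$, and those for $i$ and $-i$ are isomorphic. This proves (2).

For (3), let $\alpha$ be non-integral. On underlying modules, $\mathbb I_s$ is then an exact equivalence; see \cite{BB83} or \cite[Chapter 3, Corollary 3.22]{Mil}. So $\mathbb I_s\cL$ has an irreducible underlying module, and
\[
I^\lambda_s\varphi_\lambda(w,F)=(-q)^k\varphi_{s\lambda}(y,F')
\]
for some $k$ and some parameter. All $J_aF$ have coefficients in $q\BZ[q]$. By \eqref{eq:nonint}, the operator $I_s^\lambda$ therefore has entries in $\BZ[q]$, and permutes the basis $\delta_{w,F}$ modulo $q$. Together with (1), this forces $k=0$.

\subsection{Uniqueness and the recursion}\label{sec:unique}

\begin{lemma}\label{lem:rigid}
Let $V$ be an abelian group with operators $I^\lambda_s$. Let $b_\lambda\colon V\to\cH$ be maps such that $b_\lambda=I_s^{s\lambda}b_{s\lambda}I_s^\lambda$ for all $s$ and $\lambda$. Then
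\[
(b_\lambda f)(w)=\pi_{w,s}\big((b_{s\lambda}I^\lambda_sf)(ws)\big)\qquad(ws>w).
\]
In particular, the maps $b_\lambda$ are determined by their components at $w_0$.
\end{lemma}

\begin{proof}
The formula is the first equation of \eqref{eq:I}. The last assertion follows by descending induction on $w$.
\end{proof}

Take any family satisfying (1)--(3). By (1) it is a basis of $\cH$ for each $\lambda$. Let $\beta_\lambda$ be the semilinear involution fixing it. By (1) again, $(\beta_\lambda f)(w_0)=\overline{f(w_0)}$.

If $\alpha$ is integral, then $\beta_\lambda$ commutes with $I^\lambda_s+q$ by (2). Hence $\beta_\lambda I^\lambda_s=(I^\lambda_s+q-q^{-1})\beta_\lambda$. If $\alpha$ is not integral, then $\beta_{s\lambda}I^\lambda_s=I^\lambda_s\beta_\lambda$ by (3). In both cases Lemma \ref{lem:quad} gives
\begin{equation}\label{eq:compat}
\beta_\lambda=I_s^{s\lambda}\beta_{s\lambda}I_s^\lambda .
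\end{equation}
Lemma \ref{lem:rigid} now yields \eqref{eq:bar}. So $\beta_\lambda$ does not depend on the family.

By (1), we can write
\[
\beta_\lambda\delta_{y,F'}=\delta_{y,F'}+\sum_{z<y}\sum_{F''}R_{y,F';\,z,F''}\,\delta_{z,F''}.
\]
Fix $\lambda,w,F$ and omit them from the notation, with $P_{w,F}=1$. The invariance of $\varphi_\lambda(w,F)$ says that
\begin{equation}\label{eq:rec}
P_{z,F''}-\overline{P_{z,F''}}=\sum_{z<y\le w}\sum_{F'}\overline{P_{y,F'}}\,R_{y,F';\,z,F''}.
\end{equation}
Thus $P_{z,F''}$ is the part of positive degree of the right side. This determines the polynomials by descending induction on $z$. Only finitely many parameters occur at each step, because holonomic modules have finite length. The proof of Theorem \ref{thm:alg} is complete.\qed

We record a consequence. The $\varphi_\lambda(y,F')$ and the $\delta_{y,F'}$ span the same $\BZ[q]$-lattice, and the only bar-invariant element of $q\BZ[q]$ is $0$. Hence:

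\begin{lemma}\label{lem:recognize}
An element of $\cH$ that is fixed by $\beta_\lambda$ and congruent to $\delta_{w,F}$ modulo $q$ times this lattice equals $\varphi_\lambda(w,F)$.
\end{lemma}

\section{Character formula for irreducible modules}\label{sec:char}

\subsection{Regular case}

Setting $q=-1$ in Theorem \ref{thm:alg}(1) gives, for every $\lambda$,
\begin{equation}\label{eq:sheaf}
[\cL_\lambda(w,F)]=[\cM_\lambda(w,F)]+\sum_{y<w}\sum_{F'}P^\lambda_{w,F;\,y,F'}(-1)[\cM_\lambda(y,F')].
\end{equation}
For antidominant regular $\lambda$, taking global sections is an equivalence of categories \cite{BB81}. Theorem \ref{thm:char} follows from \eqref{eq:sheaf} and the classification in \S\ref{sec:loc}.

\subsection{Singular case}

Order $\BC$ lexicographically by real and imaginary parts. Every Weyl group orbit contains a weight $\lambda$ with $\alpha^\vee(\lambda)\le0$ for all $\alpha\in\Sigma^+$. For this $\lambda$ we use the following standard facts \cite[Chapter 3]{Mil}. The functor $\Gamma(X,-)$ is exact. It gives a bijection from the irreducible $\cD_\lambda$-modules that it does not kill to the irreducible $\fg$-modules with the given infinitesimal character. It kills an irreducible module exactly when, for some $\alpha\in\Pi$ with $\alpha^\vee(\lambda)=0$, that module is pulled back from $G/P_\alpha$ up to a line bundle.

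\begin{corollary}\label{cor:sing}
For such $\lambda$, the formulas of Theorems \ref{thm:char} and \ref{thm:line} hold with each module read as the global sections of the corresponding $\cD_\lambda$-module. The module $L(w,F)$ vanishes exactly when there is $\alpha\in\Pi$ such that $\alpha^\vee(\lambda)=0$, $ws_\alpha<w$, and $F$ is pulled back from $X_{ws_\alpha}$. The other $L(w,F)$ list the irreducible holonomic modules without repetition.
\end{corollary}

\begin{proof}
Apply $\Gamma(X,-)$ to \eqref{eq:sheaf}, and to equation \eqref{eq:line} below at $q=-1$. If $\cL_\lambda(w,F)$ is pulled back from $G/P_\alpha$, its support is a union of fibers. So $ws_\alpha<w$ and $F$ is a pullback. The converse holds because smooth pullback commutes with intermediate extension.
\end{proof}

\section{Families of Whittaker characters}\label{sec:fam}

\subsection{The Whittaker Kazhdan--Lusztig basis}

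For $\Theta\subseteq\Pi$, let $\cH_\Theta$ be the free $\BZ[q^{\pm1}]$-module with basis $\delta_C$, $C\in W_\Theta\backslash W$. If $\alpha$ is not integral for $\lambda$, put $I^\lambda_s\delta_C=\delta_{Cs}$. If it is integral, put
\[
I^\lambda_s\delta_C=
\begin{cases}
\delta_{Cs}&\text{if }Cs>C,\\
-q\,\delta_C&\text{if }Cs=C,\\
\delta_{Cs}+(q^{-1}-q)\delta_C&\text{if }Cs<C.
\end{cases}
\]
These operators satisfy the relations of Lemma \ref{lem:quad}. Recall that $w^{Cs}=w^Cs$ when $Cs\ne C$. When $Cs=C$, we have $w^C\alpha=-\gamma$ for some $\gamma\in\Theta$.

We use the combinatorial results of \cite[\S3.4, \S5.6]{Zha}. They identify $\cH_\Theta$ with a direct sum of antispherical modules for $W_\lambda$, indexed by $W_\Theta\backslash W/W_\lambda$, compatibly with the orders. An integral $I^\lambda_s+q$ acts as a Kazhdan--Lusztig generator. A non-integral $I^\lambda_s$ acts by an isomorphism of Coxeter systems which matches the parabolic subgroups. So the parabolic Kazhdan--Lusztig bases give elements
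\[
\varphi_\lambda(C)=\sum_DP^\lambda_{CD}\,\delta_D
\]
which satisfy the analogues of Theorem \ref{thm:alg}(1)--(3). Let $\beta^\Theta_\lambda$ be the semilinear involution fixing them. As in \S\ref{sec:unique}, it satisfies \eqref{eq:compat}, and it applies the bar to the coefficient of $\delta_{W_\Theta w_0}$.

\subsection{Modules on the space of characters}

Identify $N/[N,N]$ with $\BC^\Pi$. Its dual is the space of characters of $\fn$, with coordinates $\tau_\gamma$, $\gamma\in\Pi$. This space is the disjoint union of the tori
\[
T_\Theta=\{\tau\mid\tau_\gamma\ne0\text{ exactly for }\gamma\in\Theta\}.
\]
Let $j_\Theta$ be the inclusion of $T_\Theta$. For $\mu\in\fh^*$, write $\tau^\mu$ for the connection $\prod_{\gamma\in\Theta}\tau_\gamma^{\langle\mu,\varpi_\gamma^\vee\rangle}$ on $T_\Theta$.

Put $S(w)=\{\gamma\in\Pi\mid w^{-1}\gamma<0\}$. The quotient of $X_w$ by $[N,N]$ is a map $\psi_w\colon X_w\to\BC^{S(w)}$. The dual of its target is the closure of $T_{S(w)}$. For a class $A$ supported on this closure, let $\Phi_w(A)$ be $\psi_w^\dagger$ of the inverse Fourier transform of $A$. By Lemma \ref{lem:FT}, $\Phi_w$ sends irreducibles to irreducibles. The parameters $(w,\Phi_w(A))$ with $A$ irreducible are exactly those of the $[N,N]$-equivariant modules.

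Note that $\Theta\subseteq S(w)$ if and only if $w=w^C$ for some $C\in W_\Theta\backslash W$. For $E\in\sK(T_\Theta)$, define
\[
\varepsilon^\lambda_C(E)=\delta_{w,A},\qquad\text{where }w=w^C\text{ and }A=\Phi_w\big(j_{\Theta!}(E\otimes\tau^{-w\lambda})\big).
\]
As $\Theta$, $C$ and irreducible $E$ vary, these elements form a basis of the span of the $[N,N]$-equivariant parameters. Let $\iota^E_\lambda\colon\cH_\Theta\to\cH$ be the linear map $\delta_C\mapsto\varepsilon^\lambda_C(E)$.

\begin{lemma}\label{lem:iota}
We have $I^\lambda_s\iota^E_\lambda=\iota^E_{s\lambda}I^\lambda_s$.
\end{lemma}

\begin{proof}
Let $ws>w$. Then $S(ws)=S(w)\cup\{w\alpha\}$ if $w\alpha$ is simple, and $S(ws)=S(w)$ otherwise. In either case $\Phi_{ws}(A)=p^\dagger\Phi_w(A)$ for $A$ supported on the closure of $T_{S(w)}$. Since $(ws)(s\lambda)=w\lambda$, the assertion for $Cs\ne C$ follows from \eqref{eq:pikappa} and \eqref{eq:I}.

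If $Cs=C$, write $w^C=ws$, so that $\gamma=w\alpha\in\Theta$. The $\gamma$-coordinate of $\psi_{ws}$, suitably scaled, trivializes $p$. So the variable $\tau$ of Lemma \ref{lem:ops} is a multiple of $\tau_\gamma$. The operations in that lemma commute with pullback and Fourier transform in the other variables.

Our module is extended by $!$ across $\tau_\gamma=0$, so $\pi$ kills it. If $c\in\BZ$, then $\kappa$ multiplies it by $-q$. If $c\notin\BZ$, then $\kappa$ tensors $E$ with $\tau_\gamma^{-c}$. This is the required twist, because $w^Cs\lambda=w^C\lambda+c\gamma$.
\end{proof}

For irreducible $E$ on $T_\Theta$, define $R_{\Theta'}(E)\in\sK(T_{\Theta'})$ by
\[
\overline{[j_{\Theta!}E]}=\sum_{\Theta'\subseteq\Theta}j_{\Theta'!}R_{\Theta'}(E).
\]
Then $R_\Theta(E)=E$. These classes do not involve the flag variety. They are obtained by applying (T4) to one coordinate hyperplane at a time. Put
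\[
R^\mu_{\Theta'}(E)=R_{\Theta'}(E\otimes\tau^{-\mu})\otimes\tau^\mu .
\]
This class can be computed on the open set where $\tau_\gamma\ne0$ for all $\gamma\in\Theta'$. It therefore depends only on $\mu$ modulo the root lattice and the complex span of $\Theta'$.

The following formula reflects, on Grothendieck groups, the degeneration of a Whittaker sheaf to a big projective object \cite{Cam}.

\begin{proposition}\label{prop:fam}
Let $E$ be irreducible on $T_\Theta$. Define a linear map $\Xi_\lambda\colon\cH_\Theta\to\cH$ by
\[
\Xi_\lambda\delta_D=\sum_{\Theta'\subseteq\Theta}\ \sum_{D'\in W_{\Theta'}\backslash D}(-q)^{-e_\lambda(w^{D'})}\;\varepsilon^\lambda_{D'}\big(R_{\Theta'}^{\,w^{D'}\lambda}(E)\big),
\]
where $e_\lambda$ is defined using $\Theta$ as in \S\ref{sec:formula}. Then $\beta_\lambda\iota^E_\lambda=\Xi_\lambda\beta^\Theta_\lambda$.
\end{proposition}

\begin{proof}
We first show that $I^\lambda_s\Xi_\lambda=\Xi_{s\lambda}I^\lambda_s$. Fix $\Theta'$, put $x=w^{D'}$, and apply Lemma \ref{lem:iota} to each term.

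Suppose $\alpha$ is not integral. Then $s\Sigma_\lambda^+=\Sigma^+_{s\lambda}$, so $e_{s\lambda}(xs)=e_\lambda(x)$. Also $(xs)(s\lambda)=x\lambda$. So if $D's\ne D'$, the term of $D'$ goes to the term of $D's$.

If instead $D's=D'$, then $xs=s_\gamma x$ with $\gamma\in\Theta'$. The weights $xs\lambda$ and $x\lambda$ differ by a multiple of $\gamma$, so the class $R$ is unchanged. Moreover $e_{s\lambda}(x)=e_\lambda(s_\gamma x)=e_\lambda(x)$, because $s_\gamma$ permutes $\Sigma_\Theta^+-\{\gamma\}$ and $x^{-1}\gamma$ is not integral. So the term of $D'$ goes to the term of $D'$ for $s\lambda$.

Suppose $\alpha$ is integral. Then $x\lambda$ and $xs\lambda$ give the same class $R$, and $s$ permutes $\Sigma_\lambda^+-\{\alpha\}$. If $Ds\ne D$, then $x\alpha\notin\Sigma_\Theta$, so $e_\lambda(xs)=e_\lambda(x)$. The sign of $x\alpha$ is constant on $D$, so $D's>D'$ exactly when $Ds>D$. The assertion follows.

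If instead $Ds=D$, the terms with $D's=D'$ are eigenvectors with eigenvalue $-q$. The other terms come in pairs $D'<D's$, with $x\alpha\in\Sigma_\Theta^+$ and $e_\lambda(x)=e_\lambda(xs)+1$. Each pair contributes a multiple of $\varepsilon_{D's}-q^{-1}\varepsilon_{D'}$, which is also such an eigenvector. This proves the commutation.

Consequently both $\beta_\lambda\iota^E_\lambda$ and $\Xi_\lambda\beta^\Theta_\lambda$ satisfy the hypothesis of Lemma \ref{lem:rigid}. It remains to compare components at $w_0$. Let $f_0$ be the coefficient of $\delta_{W_\Theta w_0}$ in $f$, and put $E'=E\otimes\tau^{-w_0\lambda}$. Since $e_\lambda(w_0)=0$, the two components are
\[
\overline{f_0}\;\Phi_{w_0}\big(\overline{[j_{\Theta!}E']}\big)\qquad\text{and}\qquad
\overline{f_0}\;\Phi_{w_0}\Big(\sum_{\Theta'}j_{\Theta'!}R_{\Theta'}(E')\Big).
\]
They agree by the definition of $R_{\Theta'}$.
\end{proof}

\subsection{Points and lines}

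If $E$ is supported at a point $\eta\in T_\Theta$, then $R_{\Theta'}(E)=0$ for $\Theta'\ne\Theta$. The element $\varepsilon_C^\lambda(E)$ is then the class of a standard Whittaker sheaf. By Proposition \ref{prop:fam} and Lemma \ref{lem:recognize}, $\iota^E_\lambda\varphi_\lambda(C)$ is the class of its irreducible quotient. This recovers Zhao's formula.

In particular, write $\delta_x=\delta_{x,\cO}$ and $\varphi_\lambda(z)=\varphi_\lambda(z,\cO)$. The case $\Theta=\varnothing$ gives
\[
\delta_x=\sum_{z\in xW_\lambda}Q^\lambda_{xz}\,\varphi_\lambda(z).
\]

\begin{proof}[Proof of Theorem \ref{thm:line}]
Let $K\subset N$ be the subgroup with Lie algebra $\ker\eta$. An irreducible module on which $\ker\eta$ acts locally nilpotently localizes to an irreducible $K$-equivariant $\cD_\lambda$-module, and conversely. Let $F$ be the associated module on a cell $X_w$, as in \S\ref{sec:loc}.

If $w$ is not of the form $w^C$, then $K$ is transitive on $X_w$ and $F=\cO$. If $w=w^C$, then $K\backslash X_w=\BA^1$, and $F$ is the pullback of an irreducible module over the first Weyl algebra. Such a module is holonomic. Its Fourier transform is either the point module at $0$, which gives $F=\cO$, or the intermediate extension of an irreducible module on $\BC^*$. This proves the classification.

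Regard $E$ as a module on $T_\Theta$ supported on $\BC^*\eta$. The connection $\tau^{x\lambda}$ restricts to this curve with exponent $a(x)$. Put $J_a=\sum_kn^a_k(-q)^k$. The closure of the curve adds only the origin, so (T4) gives
\[
\varepsilon^\lambda_D(E)=\delta_{w^D,F_D}+J_{a(w^D)}\,\delta_{w^D},\qquad
R^{x\lambda}_\varnothing(E)=\overline{J_{a(x)}}-J_{a(x)},
\]
and $R^{x\lambda}_{\Theta'}(E)=0$ for $\varnothing\ne\Theta'\ne\Theta$.

Let $Z=\iota^E_\lambda\varphi_\lambda(C)$. The function $a$ is constant on each coset $xW_\lambda$. Therefore Proposition \ref{prop:fam} and \eqref{eq:m} give
\[
\beta_\lambda Z=Z-\sum_zg_z\,\varphi_\lambda(z),\qquad g_z=\big(J_{a(z)}-\overline{J_{a(z)}}\big)m_{Cz}.
\]
Since $\beta_\lambda$ is an involution, $\overline{g_z}=-g_z$. Thus $g_z=b_z-\overline{b_z}$, where $b_z\in q\BZ[q]$ is the part of positive degree of $g_z$. The element $Z-\sum_zb_z\varphi_\lambda(z)$ is then fixed by $\beta_\lambda$, and is congruent to $\delta_{w^C,F_C}$ modulo $q$. By Lemma \ref{lem:recognize},
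\begin{equation}\label{eq:line}
\varphi_\lambda(w^C,F_C)=\sum_DP^\lambda_{CD}\big(\delta_{w^D,F_D}+J_{a(w^D)}\delta_{w^D}\big)-\sum_zb_z\,\varphi_\lambda(z).
\end{equation}

Finally, put $v=-q$. The part of positive degree of $(v^k-v^{-k})\sum_i\mu^i_{Cz}v^i$ has the value
\[
\sum_{i>-k}\mu^i_{Cz}-\sum_{i>k}\mu^i_{Cz}=\sum_{-k<i\le k}\mu^i_{Cz}
\]
at $v=1$. Setting $q=-1$ in \eqref{eq:line} and taking global sections gives the formula.
\end{proof}

\section{An example}\label{sec:example}

Let $\lambda$ be antidominant, regular and integral, and let $\eta$ be non-degenerate. Then there is only one coset $C=W$, and the standard Whittaker module is irreducible. Take any irreducible module on $\BA^1$ other than $\cO$, and let $F$ be its pullback to the open cell. Let $n_k$ be the number of unipotent Jordan blocks of size $k$ of its Fourier transform at $0$.

Here $e_\lambda(x)=\ell(w_0x)$. Write $P^{\mathrm{KL}}$ for the polynomials of \cite{KL}, and put $v=-q$ and $d=\ell(w_0z)$. The inversion formula of \cite{KL} gives
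\[
m_{Cz}=v^{d}\sum_yv^{-2\ell(y)}P^{\mathrm{KL}}_{y,w_0z}(v^{-2}).
\]
This is the centered Poincar\'e polynomial of the intersection cohomology of the Schubert variety $\overline{X}_{w_0z}$. Theorem \ref{thm:line} therefore says that $M(w_0,F)$ contains $L(w_0,F)$ once, and that its other multiplicities are
\[
[M(w_0,F):L(z\lambda)]=\sum_kn_k\Big(\sum_{-k<i\le k}\dim IH^{d+i}(\overline X_{w_0z})-P^{\mathrm{KL}}_{1,w_0z}(1)\Big).
\]
So global intersection cohomology enters alongside the local one.

For $\fg=\mathfrak{sl}_3$, the polynomials $m_{Cz}$ for $\ell(z)=3,2,1,0$ are
\[
1,\qquad v+v^{-1},\qquad v^2+2+v^{-2},\qquad v^3+2v+2v^{-1}+v^{-3}.
\]
Each Jordan block of size $k$ contributes the following amount to the multiplicity of $L(z\lambda)$.
\[
\begin{array}{c|cccc}
&k=1&k=2&k=3&k\ge4\\\hline
\ell(z)=3&0&0&0&0\\
\ell(z)=2&0&1&1&1\\
\ell(z)=1&1&2&3&3\\
\ell(z)=0&1&3&4&5
\end{array}
\]
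Every column occurs. Indeed, the irreducible hypergeometric module defined by $(\tau\partial_\tau)^k-\tau$ has a single block, of size $k$.

\end{document}
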